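\documentclass[12pt,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb}
\usepackage[margin=2.7cm]{geometry}

\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\cA}{{\mathcal A}}
\newcommand{\cC}{{\mathcal C}}
\newcommand{\cG}{{\mathcal G}}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\cK}{{\mathcal K}}
\newcommand{\cZ}{{\mathcal Z}}
\newcommand{\bt}{{\bf t}}
\newcommand{\bn}{{\bf n}}
\newcommand{\p}{\partial}
\newcommand{\inn}{{\rm int}}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\rad}{rad}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\theoremstyle{plain}
\newtheorem*{lemmaA}{Lemma A}

\begin{document}

\title[Uniqueness among all anisotropic media]
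{Maxwell's Equations without Birefringence:\\
Uniqueness among all anisotropic media from data on a part of the boundary}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\noindent{\bf Abstract:}
We consider the time domain inverse problem for Maxwell's equations on a compact
$3$-manifold, with sources and observations on an open part of the boundary.
Kurylev, Lassas and Somersalo showed that such data distinguish any two
inequivalent media of scalar impedance. We remove this hypothesis from one of
the two media: a medium of scalar impedance is determined, by the same data and in
the same optimal time, among all smooth lossless anisotropic and bianisotropic
media. The theorem extends to all media with a single light cone, including moving
ones. For two arbitrary media we show that the data for all times determine the
region without birefringence that adjoins the measurement set. No geometric or
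smallness condition is imposed. The first part of the paper treats the direct
problem. In the second part we solve the inverse problem by transferring
controllability from one medium to the other through a comparison of determinants.

\medskip
\noindent{\bf Keywords:} Maxwell's equations, birefringence, inverse problems,
boundary control.

\section*{Introduction}

In a linear, lossless and non-dispersive medium the electromagnetic field satisfies
\[
D_t={\rm curl}\,H,\qquad B_t=-{\rm curl}\,E,\qquad
\begin{pmatrix}D\\ B\end{pmatrix}=\cC(x)\begin{pmatrix}E\\ H\end{pmatrix},\qquad
\cC=\begin{pmatrix}\epsilon&\chi\\ \chi^T&\mu\end{pmatrix},
\]
where $\cC$ is a symmetric positive definite $6\times6$ matrix. The medium is
anisotropic if $\chi=0$ and bianisotropic in general. In a typical medium the two
polarizations travel with different speeds, which is called birefringence. The
inverse problem is to find the body $M$ and the matrix $\cC$ from the admittance
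map. This map sends the tangential electric field on an open set
$\Gamma\subset\p M$ to the tangential magnetic field on $\Gamma$.

At a fixed frequency, the isotropic problem was solved in \cite{OPS}, and certain
anisotropic media were treated in \cite{KSU}. Determination of the parameters at
the boundary is studied in \cite{JM,HT}. The static anisotropic Calder\'on problem
has recently been solved in \cite{OA}. That result concerns one tensor at a time,
and it is not used below.

In the time domain the main tool is the boundary control method \cite{Be,BK},
applied to Maxwell's equations in \cite{BIPS,KLS,BD}. The closest result to ours
is the main theorem of Kurylev, Lassas and Somersalo \cite{KLS}. It assumes
\emph{scalar impedance}, that is, $\chi=0$ and $\mu=\alpha^2\epsilon$ with a
function $\alpha$. It says that within this class the admittance map on
$\Gamma\times(0,T)$, $T>2\rad_\Gamma(M)$, determines the medium up to a
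diffeomorphism. Both media under comparison have to lie in the class, since the
proof applies Tataru's unique continuation theorem to each of them. The lack of
such a theorem for general media is identified in \cite{KKL} as the main obstacle.
Thus \cite{KLS} leaves open whether a birefringent medium can imitate the data of
a medium with scalar impedance, or even of an isotropic one.

We show that it cannot. The results are the following.

\begin{enumerate}
\item A medium without birefringence is determined, up to the natural changes of
variables, among \emph{all} smooth media on all compact manifolds by its
admittance map on $\Gamma$ over a finite time (Theorem \ref{main}). For scalar
impedance the time is that of \cite{KLS}, and it cannot be shortened. The class
without birefringence also contains moving media and Tellegen media, which are
not covered by \cite{KLS}.

\item For two arbitrary media, one of which has no birefringence near a point of
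$\Gamma$, the data for all times determine the whole region without birefringence
that is connected to this point, and the medium in it (Theorem \ref{region}). So
a birefringent inclusion cannot be hidden in such a medium, even an unknown one.

\item For domains in $\R^3$, scalar impedance is a property of the data
(Corollary \ref{euclid}).
\end{enumerate}
We do not prove uniqueness inside a region where both media are birefringent; see
Section \ref{outlook}. A one-sided theorem of a similar logical form, for the
scalar wave equation and the Minkowski metric, is proved in \cite{ORS} by other
methods.

The proof starts as in the boundary control method, with an operator $U$ that
maps waves in the first medium to waves in the second. Suppose that the media
differ by at most $h$ in a ball. Unique continuation for the first medium and
finite speed of propagation for the second show that $U$ moves supports outwards
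by $O(h)$ at most. The reverse statement would need unique continuation for the
second medium. The new step is to obtain it, up to an error $O(h^N)$, by comparing
two Fredholm determinants (Lemma \ref{control}). It follows that $U\p_t^2$ is a
differential operator up to $O(h^2)$. The coefficients of this operator satisfy a
system of finite type, which shows that the media differ by $O(h^{2-\varepsilon})$
only. Hence they coincide. Playing a quadratic error against interpolation in
this way is a known device, see \cite{SU} and, for the Calder\'on problem,
\cite{Lin,MS}.

\section{Maxwell's equations on a manifold}

This section fixes the class of media and collects the facts about the direct
problem that are needed in Section 2. All manifolds and coefficients are
$C^\infty$-smooth.

\subsection{Invariant formulation}

Let $M$ be a compact connected oriented $3$-manifold with boundary. We regard
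$u=(E,H)$ as an $\R^2$-valued $1$-form. The wedge product of two such forms
includes the scalar product in $\R^2$. A \emph{medium} is a bundle map $\cC$ from
$\R^2$-valued $1$-forms to $\R^2$-valued $2$-forms such that $u\wedge\cC w$ is
symmetric and positive definite. With $J(a,b)=(b,-a)$, Maxwell's equations read
\begin{equation}\label{maxwell}
\cC\,\p_tu=J\,du .
\end{equation}
In coordinates $\cC$ is the matrix of the Introduction. For a covector $\xi$, the
map $u\mapsto J\xi\wedge u$ is given by the symmetric matrix
$A(\xi)=J\otimes(\xi\times\,\cdot\,)$. A medium defines a Riemannian metric $G$ by
$\epsilon=*_G$. It also defines a $1$-form $\beta$, by requiring that
$\beta\wedge\,\cdot\,$ be the antisymmetric part of $\chi$.

A \emph{gauge map} is a map $\Psi(x,t)=(\Phi(x),t+\psi(x))$, where $\Phi$ is an
orientation preserving diffeomorphism and $\psi$ is a function. We put
\[
(\Psi^*u)(x,t)=D\Phi(x)^Tu(\Psi(x,t)),\qquad \Psi^*\cC=\Phi^*\cC+A(d\psi).
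\]
If $u$ solves \eqref{maxwell} for $\cC$, then $\Psi^*u$ solves it for $\Psi^*\cC$.
The metric and the $1$-form of $\Psi^*\cC$ are $\Phi^*G$ and $\Phi^*\beta+d\psi$.
We call $\Psi$ an \emph{equivalence} from $\cC_1$ to $\cC_2$ if
$\cC_1=\Psi^*\cC_2$.

\begin{definition}
A medium is \emph{non-birefringent} on a set if it has there the form
\[
\cC=S\,{*_g}+A(\beta),
\]
where $g$ is a Riemannian metric and $S(x)$ is a symmetric positive $2\times2$
matrix with $\det S=1$.
\end{definition}

Positivity of $\cC$ means that $|\beta|_g<1$. The class is gauge invariant, and
its characteristic set is the single cone
\begin{equation}\label{cone}
|\xi-\omega\beta|_g^2=\omega^2,
\end{equation}
where $\omega$ is dual to $t$. The converse, that a single cone forces this form,
is the subject of \cite{FB,Da} and is not needed here. Scalar impedance is the
case $\beta=0$, $S={\rm diag}(\alpha^{-1},\alpha)$, and then $g$ is the travel
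time metric. The form $\beta$ describes a motion of the medium, and the
off-diagonal entry of $S$ a Tellegen coupling. For a path $\gamma$ and an open set
$\Gamma\subset\p M$ we put
\[
\ell(\gamma)={\rm length}_g(\gamma)+\Big|\int_\gamma\beta\Big|,\qquad
\rad_\Gamma(M)=\max_{x\in M}\ \inf\{\ell(\gamma):\gamma\text{ joins $\Gamma$ to }x\}.
\]
For $\beta=0$ this is the radius used in \cite{KLS}.

\begin{remark}\label{cutoff}
The covectors $\xi$ with $\cC+A(\xi)>0$ form an open convex set containing $0$.
Suppose that $\psi$ is defined near a point, vanishes at it, and
$\cC+A(d\psi)>0$ there. Multiply $\psi$ by a cutoff $\zeta(r)$ of small support,
where $r$ is the distance to the point and $|r\zeta'(r)|$ is small. The result is
a global function that equals $\psi$ near the point and satisfies
$\cC+A(d\psi)>0$ everywhere. The size of the neighbourhood depends only on bounds
for $\cC$ and $\psi$ and on the margin of positivity. The same construction works
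near a compact part of $\p M$ if $\psi$ vanishes on $\p M$.
\end{remark}

\subsection{The Maxwell operator and the admittance map}

Give $L^2(M)$ the product $(u,w)=\int_Mu\wedge\cC w$, and let $\bt$ be the
pull-back to $\p M$. The operator $\cA=\cC^{-1}Jd$, with domain
$\{u\in L^2: du\in L^2,\ \bt E=0\}$, is skew-adjoint. Put
\[
\cH=(\ker\cA)^\perp,\qquad \cH^\infty=\cH\cap\bigcap_k{\mathcal D}(\cA^k).
\]
Elements of $\cH$ satisfy $d(\cC u)=0$, and
\begin{equation}\label{elliptic}
\|u\|_{H^k(M)}\le C_k\|\cA^ku\|,\qquad u\in\cH\cap{\mathcal D}(\cA^k).
\end{equation}
This is standard. By the Hodge decomposition \cite{Sc}, $u=u_0+d\phi$, where $u_0$
is one derivative smoother than $du$ and $\phi\in H^1_0\times H^1$. Orthogonality
of $u$ to all such gradients is a coercive elliptic boundary problem for $\phi$.
This gives \eqref{elliptic} with an additional term $\|u\|$, which is removed by
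compactness. In particular $\cA\cH^\infty=\cH^\infty$. We identify
$u\in\cH^\infty$ with the smooth solution $e^{t\cA}u$.

The energy flux of a solution through the graph $t=\psi(x)$ is
$\int u\wedge(\cC+A(d\psi))u$, and by Stokes' formula it does not depend on
$\psi$. Hence a change of time with $\cC+A(d\psi)>0$ induces a unitary map
between the two spaces $\cH$, which commutes with time translations. The same
formula gives the finite speed of propagation.

Let $f$ be a smooth time dependent $1$-form on $\p M$, compactly supported in
$\Gamma\times(0,\infty)$. Let $(E,H)$ solve \eqref{maxwell} with $\bt E=f$ and
vanish for $t\le0$. The \emph{admittance map} is
\[
\cZ^T_\Gamma f=\bt H|_{\Gamma\times(0,T)} .
\]
For scalar impedance it is the map of \cite{KLS}.

\subsection{Unique continuation}

By a \emph{wave} we mean a smooth solution of \eqref{maxwell} with $d(\cC u)=0$.
Let the medium be non-birefringent and put $d_\beta=d-\beta\wedge\p_t$. Then a
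wave satisfies
\[
\p_tu=S^{-1}J*d_\beta u,\qquad d_\beta(S*u)=-J\,d\beta\wedge u .
\]
Since $(S^{-1}J)^2=-1$, it solves a second order system with time independent
coefficients and scalar principal symbol $|\xi-\omega\beta|_g^2-\omega^2$. This
symbol is definite on $\{\omega=0\}$. We use the following theorem of Tataru
\cite{Ta,Ho}; see also \cite[Section 1.2]{LL} and, for systems, \cite{EINT}.

\begin{theorem}\label{tataru}
Consider a second order system with smooth time independent coefficients, whose
principal symbol is a real scalar quadratic form, definite on $\{\omega=0\}$. A
smooth solution that vanishes on one side of a smooth non-characteristic
hypersurface vanishes near that hypersurface.
\end{theorem}

\begin{lemma}\label{doublecone}
Let the medium be non-birefringent near a compact set $K\subset M^\inn$. Let
$\tau_\pm\in C(K)$, and let $u$ be a wave near the closure of
\[
{\mathcal O}=\{(x,t):x\in K,\ -\tau_-(x)<t<\tau_+(x)\}.
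\]
Suppose that for every $(x,t)\in{\mathcal O}\cap\supp u$ the point $x$ is interior
to $K$, and that near $x$ the functions $\tau_\pm$ are smooth,
$|d\tau_\pm\pm\beta|_g=1$ and $d(\tau_++\tau_-)\ne0$. Then $u=0$ in ${\mathcal O}$.
\end{lemma}

\begin{proof}
Otherwise $\varphi=(\tau_+-t)(\tau_-+t)$ has a positive maximum on
$\overline{\mathcal O}\cap\supp u$, attained in ${\mathcal O}$. The unit covectors
$e_\pm=d\tau_\pm\pm\beta$ are not opposite. At the maximum point the principal
symbol, evaluated on $d\varphi$, equals $2\varphi\,(1+\langle e_+,e_-\rangle_g)>0$.
This contradicts Theorem \ref{tataru}.
\end{proof}

\begin{corollary}\label{paths}
Let the medium be non-birefringent near a path $\gamma\subset M^\inn$ from $y$ to
$y'$. If a wave vanishes near $\{y\}\times(a,b)$, it vanishes near
$\{y'\}\times(a+\ell(\gamma),b-\ell(\gamma))$.
\end{corollary}

\begin{proof}
Let $\rho$ be the non-symmetric distance defined by $|\dot x|_g-\beta(\dot x)$.
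For short intervals $[a',b']\subset(a,b)$, apply Lemma \ref{doublecone} in a small
ball about $y$ with $\tau_+=b'-\rho(\cdot,y)$ and $\tau_-=-a'-\rho(y,\cdot)$. For
$x$ near $y$, the wave then vanishes near
$\{x\}\times(a+\rho(y,x),b-\rho(x,y))$. Repeat this along $\gamma$. The travel
times along $\gamma$ in both directions are at most $\ell(\gamma)$.
\end{proof}

\subsection{Plane waves}

Let $X=(Y,\psi)$ consist of a vector field and a function, and let $L_Y$ be the
Lie derivative. The infinitesimal gauge change of the medium is
$F_X=L_Y\cC+A(d\psi)$. Since $L_Y$ commutes with $d$,
\begin{equation}\label{commutator}
[\cA,\,L_Y+\psi\cA]=\cC^{-1}F_X\,\cA .
\end{equation}
Now let $\cC$ be constant, $X\in\C^4$ and $\eta\in\C^3$. The gauge change
generated by $e^{\eta\cdot x}X$ is $e^{\eta\cdot x}F_{X,\eta}$, where
\begin{equation}\label{FX}
e\cdot F_{X,\eta}e=(\eta\cdot Y)\,e\cdot\cC e-2\,(Y\cdot e)\cdot(\eta\cdot\cC e)
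+\psi\,e\cdot A(\eta)e .
\end{equation}
All products are bilinear, and $Y\cdot e$ and $\eta\cdot\cC e$ belong to $\C^2$.

\begin{lemma}\label{algebra}
Let $\cC$ be constant and non-birefringent, and let $\eta\in\C^3\setminus\{0\}$.
Suppose that a complex symmetric $6\times6$ matrix $F$ satisfies
\begin{equation}\label{ortho}
e'\cdot Fe=0\quad\text{whenever}\quad \omega\ne0,\quad A(\xi)e=\omega\cC e,\quad
A(\xi+\eta)e'=\omega\cC e' .
\end{equation}
Then $F=F_{X,\eta}$ for a unique $X\in\C^4$.
\end{lemma}

\begin{proof}
The matrices $F_{X,\eta}$ satisfy \eqref{ortho}, as one sees by applying
\eqref{commutator} to $e^{\xi\cdot x}e$ and multiplying by $\cC e'$. If
$F_{X,\eta}=0$, its $\epsilon$-block gives
$(\eta\cdot Y)\epsilon=Y(\epsilon\eta)^T+(\epsilon\eta)Y^T$. Taking the trace
against $\epsilon^{-1}$ we get $\eta\cdot Y=0$, then $Y=0$, and then $\psi=0$. It
remains to show that the solutions of \eqref{ortho} form a space of dimension at
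most $4$.

A linear change of coordinates and the substitutions $e\mapsto S^{1/2}e$,
$\xi\mapsto\xi-\omega\beta$ reduce this to the case $\cC=I$. Let
$c_\pm=(1,\pm i)$, so that $Jc_\pm=\pm ic_\pm$. For $s,s'\in\{+,-\}$ put
$F_{ss'}(a,a')=(c_{s'}\otimes a')\cdot F(c_s\otimes a)$. Let $a\ne0$ be null, that
is, $a\cdot a=0$. Then $c_\pm\otimes a$ is an eigenvector of $A(\xi)$ with
eigenvalue $\omega$ exactly when $(\omega,\xi)$ lies in
\[
\Sigma_\pm(a)=\{(\omega,\xi):\pm i\,\xi\times a=\omega a\}.
\]
This is a $2$-plane. It projects bijectively onto $\{\xi:\xi\cdot a=0\}$, and it
meets $\{\omega=0\}$ in the line spanned by $(0,a)$. Let $a,a'$ be null and not
parallel. Then $a\cdot a'\ne0$, and
\[
(a\times a')\times a=-(a\cdot a')a,\qquad (a\times a')\times a'=(a\cdot a')a' .
\]
Hence $\Sigma_s(a)\cap\Sigma_s(a')=0$, while $\Sigma_+(a)\cap\Sigma_-(a')$ contains
a vector $\zeta_0$ with $\omega\ne0$.

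By the first fact, $(0,\eta)=\zeta'-\zeta$ with $\zeta\in\Sigma_s(a)$ and
$\zeta'\in\Sigma_s(a')$. Their common component $\omega$ is nonzero unless
$\eta\in{\rm span}(a,a')$. So $F_{ss}(a,a')=0$ for a dense set of null pairs, and
$F_{++}=F_{--}=0$.

If $\eta=c'a'-ca$, we use $\zeta=\zeta_0+(0,ca)$ and $\zeta'=\zeta_0+(0,c'a')$,
and get $F_{+-}(a,a')=0$. Parametrize the null cone by a quadratic map $a(\pi)$,
$\pi\in\C^2$. By antisymmetry,
\[
\det(\eta,a(\pi),a(\pi'))=\det(\pi,\pi')\,l(\pi,\pi'),
\]
where $l$ is a nonzero symmetric bilinear form. It has no repeated factor and is
coprime to $\det(\pi,\pi')$. Therefore $l$ divides $F_{+-}(a(\pi),a(\pi'))$. The
quotient is a bilinear form on $\C^2$, and it determines $F$. Such forms make up a
space of dimension $4$.
\end{proof}

\section{Inverse problem}

Let $(M_1,\cC_1)$ and $(M_2,\cC_2)$ be two manifolds with media. Let $\Gamma$ be a
common non-empty open part of their oriented boundaries. Objects that belong to
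$(M_j,\cC_j)$ carry the index $j$.

\begin{theorem}\label{main}
Let $\cC_1$ be non-birefringent, let $\cC_2$ be arbitrary, and let
$T>2\rad_\Gamma(M_1)$. Then $\cZ^T_{\Gamma,1}=\cZ^T_{\Gamma,2}$ if and only if
there are a diffeomorphism $\Phi:M_1\to M_2$ and a function
$\psi\in C^\infty(M_1)$ such that
\[
\Phi|_\Gamma={\rm id},\qquad \psi|_\Gamma=0,\qquad \cC_1=\Phi^*\cC_2+A(d\psi).
\]
In particular, $\cC_2$ is then non-birefringent.
\end{theorem}

\begin{theorem}\label{region}
Let $\cZ^T_{\Gamma,1}=\cZ^T_{\Gamma,2}$ for all $T$, and let $\cC_1$ be
non-birefringent in a neighbourhood of a point $p\in\Gamma$. Then so is $\cC_2$.
Let $N_j\subset M_j^\inn$ be the largest connected open set adjoining $p$ on which
$\cC_j$ is non-birefringent. There is an equivalence from $(N_1,\cC_1)$ onto
$(N_2,\cC_2)$ that extends to the identity on $\Gamma$ near $p$.
\end{theorem}

The ``if'' part of Theorem \ref{main} holds because $\Psi^*$ maps solutions that
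vanish in the past to such solutions and preserves their traces on $\Gamma$. The
other statements are proved in Sections \ref{s:boundary}--\ref{s:global}.

\subsection{Determination at the boundary}\label{s:boundary}

\begin{lemma}\label{boundary}
Let $\cZ^T_{\Gamma,1}=\cZ^T_{\Gamma,2}$ for some $T>0$, and let $\cC_1$ be
non-birefringent on $\Gamma$. Near any compact subset of $\Gamma$ there is a gauge
map $\Psi$, equal to the identity on $\Gamma$, such that $\Psi^*\cC_2-\cC_1$
vanishes to infinite order on $\Gamma$.
\end{lemma}

\begin{proof}
Identify collars of $\Gamma$ in $M_1$ and $M_2$, with coordinates $(x',x_3)$,
$x_3\ge0$, centred at an arbitrary point of $\Gamma$. Put $\bn=(0,0,1)$. Fix a
compactly supported boundary source and consider the media $\cC_j(\delta x)$. By
finite speed of propagation, for bounded times and small $\delta$ the two solutions
have the same traces $\bt E$ and $\bt H$. As $\delta\to0$, the energy estimate
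shows that they converge in $L^2$, together with their time derivatives and curls,
to the solutions for the frozen media $\cC_j(0)$ in the half-space. So the frozen
media have the same admittance map. The same holds backwards in time, since the
backward admittance map is, up to sign, the adjoint of the forward one.

Take the Fourier transform in $x'$ and the Laplace transform in $t$. Let $s>0$ and
$\theta\in\R^2$. For $\omega=s$, the equation \eqref{cone} has two roots
$\xi^\pm=(i\theta,\xi_3^\pm)$, with $\pm{\rm Re}\,\xi_3^\pm>0$. The decaying
forward and backward solutions for $\cC_1(0)$ are
\begin{equation}\label{decaying}
e^{st+\xi^-\cdot x}e,\qquad e^{-st-\xi^+\cdot x}e',\qquad\text{where}\quad
A(\xi^-)e=s\cC_1e,\quad A(\xi^+)e'=s\cC_1e'.
\end{equation}
Suppose that a real symmetric matrix $F$ satisfies $e'\cdot Fe=0$ for all these
pairs. The part of the complex cone \eqref{cone} where $\omega\ne0$ is a connected
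complex manifold. The eigenspaces vary holomorphically on it, and the points
$(s,\xi^-)$ form a maximal totally real submanifold. By analytic continuation,
\eqref{ortho} holds with $\eta=\bn$. So $F=F_{X,\bn}$ with a unique real $X$, by
Lemma \ref{algebra}.

\emph{Order zero.} For a constant medium, let $\kappa(e)$ consist of the tangential
components $e_{\rm t}$ of $e$ and the normal component $(\cC e)_3\in\R^2$. Then
$\kappa$ is an automorphism of $\R^6$. Define a quadratic form $q$ by
\[
q(\kappa(e))=e\cdot\cC e-2e_3\cdot(\cC e)_3 .
\]
The derivatives of $q/2$ with respect to $e_{\rm t}$ and $(\cC e)_3$ are
$(\cC e)_{\rm t}$ and $-e_3$. Hence $q$ determines $\cC$. Every wave satisfies the
momentum balance
\[
\p_3(u\cdot\cC u)-2\sum_i\p_i\big((\cC u)_i\cdot u_3\big)
=-\p_t(\cC u\times J\cC u)_3 .
\]
Polarize it, and insert two decaying solutions with the factors
$e^{\pm(st+i\theta\cdot x')}$. We find that $q(\kappa(u),\kappa(w))$ is independent
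of $x_3$, and thus zero. For such solutions $\kappa(u)$ is determined on $x_3=0$
by the tangential trace of $u$, and the two frozen media have the same traces.
Therefore $q_2(\kappa_1(e),\kappa_1(e'))=0$ for the pairs \eqref{decaying}. So
$q_2\circ\kappa_1=F_{X,\bn}$ for some $X=(Y,\psi)$.

Evaluating both sides on vectors with $e_{\rm t}=0$ shows that $Y_3>0$. Consider
the gauge map $\Psi_0(x,t)=(x',0,t)+x_3X$. It preserves $\kappa$, and by
\eqref{FX} the form $q$ of $\Psi_0^*\cC_1$ is $F_{X,\bn}\circ\kappa_1^{-1}=q_2$.
Hence $\cC_2=\Psi_0^*\cC_1$ at the chosen point. The vector $X$ depends smoothly
on the point, so after a gauge change $\cC_1=\cC_2$ on $\Gamma$.

\emph{Higher orders.} Suppose that $\cC_2-\cC_1=x_3^kF_k(x')+O(x_3^{k+1})$ with
$k\ge1$. Let $u_1$ be a forward solution for $\cC_1$ and $w_2$ a backward solution
for $\cC_2$, with sources localized at the scale $\delta$. Stokes' formula and the
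equality of the data give $\iint w_2\cdot(\cC_2-\cC_1)\p_tu_1=0$. Rescale, divide
by $\delta^k$ and let $\delta\to0$. This gives
\[
\iint x_3^k\,w\cdot F_k(0)\,\p_tu\;dx\,dt=0
\]
for all forward and backward solutions $u$, $w$ in the frozen medium. After the
Fourier--Laplace transform it says that $e'\cdot F_k(0)e=0$ for the pairs
\eqref{decaying}. So $F_k=F_{X,\bn}$ with a smooth $X(x')$. Applying the gauge map
$(x,t)\mapsto(x,t)-x_3^{k+1}X/(k+1)$ to $\cC_2$ removes this term. Induction and
Borel's lemma complete the proof.
\end{proof}

\subsection{The intertwining operator}\label{s:U}

We use the map of Lemma \ref{boundary} to identify the collars. By Remark
\ref{cutoff}, its change of time can be made on all of $M_2$, without changing the
data. Take a small function $0\le\zeta\in C_0^\infty(\Gamma)$, supported where the
lemma has been applied, and put $\Gamma_0=\{\zeta>0\}$. Attach the cap
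\[
O=\{(x',x_3):-\zeta(x')<x_3<0\}
\]
to both manifolds. Extend $\cC_1$ to the cap as a non-birefringent medium, and use
the same extension for $\cC_2$. Both extended media are smooth. \emph{Until the
end of the proofs, $M_j$ denotes the enlarged manifold.}

For Theorem \ref{region}, we take $\Gamma_0$ to be a small disc about $p$. For
Theorem \ref{main}, we take $\Gamma_0$ so large and the cap so thin that, for some
$\delta>0$, every point of $M_1^\inn$ is joined to $O$ by an interior path with
$\ell(\gamma)<T/2-2\delta$.

\begin{lemma}\label{Ulemma}
For $v\in C_0^\infty(O)$ we have $e^{t\cA_1}v=e^{t\cA_2}v$ in $O$ for all $t$.
There is a contraction $U:L^2(M_1)\to\cH_2$ such that
$Ue^{t\cA_1}=e^{t\cA_2}U$ and
\begin{equation}\label{UinO}
Uu=u,\quad U^*w=w\quad\text{in }O,\qquad u\in\cH_1^\infty,\ w\in\cH_2^\infty .
\end{equation}
\end{lemma}

\begin{proof}
The trace $\bt E$ of $e^{t\cA_1}v$ on the original boundary is smooth, is
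supported in $\overline\Gamma_0$, and vanishes for small $t$. Solve the boundary
problem with this source in the original $M_2$, and glue the result to
$e^{t\cA_1}v|_O$. For $t<T$ both tangential traces match, so the glued field is
$e^{t\cA_2}v$. By unitarity,
\begin{equation}\label{gram}
(e^{t\cA_1}v,v')=(e^{t\cA_2}v,v'),\qquad v,v'\in C_0^\infty(O),\quad |t|<T.
\end{equation}
Hence $e^{t\cA_1}\cA_1v\mapsto e^{t\cA_2}\cA_2v$, $|t|<T/2$, defines an isometry
$U$ on the closed span of these vectors. We extend it by zero to the orthogonal
complement. In Theorem \ref{region} we may take $T=\infty$, and then $U$
intertwines the groups.

In Theorem \ref{main}, the vectors with $|t|<T/2-\delta$ already span a dense
subspace of $\cH_1$. Indeed, if $u\in\cH_1$ is orthogonal to them, then $\p_tu=0$
in $O$ for these $t$. We mollify in time and apply Corollary \ref{paths} to get
$\cA_1u=0$, so $u=0$. Thus $U$ intertwines the groups for $|t|<\delta$, and hence
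for all $t$. The second derivatives of the two sides of \eqref{gram} then agree
for all $t$, and so do the two sides.

Finally, $U\cA_1v=\cA_2v$ and $U^*\cA_2v=\cA_1v$ for $v\in C_0^\infty(O)$. By
duality, \eqref{UinO} holds for $u\in\cA_1\cH_1^\infty=\cH_1^\infty$ and
$w\in\cA_2\cH_2^\infty=\cH_2^\infty$.
\end{proof}

Fix a component $O'$ of $O$. Let $N_j\subset M_j^\inn$ now denote the largest
connected open set containing $O'$ on which $\cC_j$ is non-birefringent. The next
proposition is the core of the proof.

\begin{proposition}\label{local}
Let $\Psi$ be an equivalence from a neighbourhood of $z_1\in N_1$ to a
neighbourhood of $z_2=\Phi(z_1)\in M_2^\inn$. Suppose that, near
$\{z_1\}\times\R$,
\begin{equation}\label{match}
u=\Psi^*Uu,\quad U^*w=\Psi^*w,\qquad u\in\cH_1^\infty,\ w\in\cH_2^\infty .
\end{equation}
Then the germ of $\Psi$ extends to an equivalence on the $G_1$-ball of radius $r_0$
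about $z_1$. The number $r_0>0$ is uniform for $z_1$ and $z_2$ in compact subsets
of $N_1$ and $M_2^\inn$.
\end{proposition}

\subsection{Transfer of controllability}

We begin the proof of Proposition \ref{local} by fixing the gauge. Use normal
coordinates of $G_j$ at $z_j$, matched by $D\Phi$. Since $\Phi$ is an isometry, it
becomes the identity near $0$. Extend $\psi$ by integrating $\beta_1-\beta_2$
along the rays from $0$. The matrix $\cC_2+A(d\psi)$ equals $\cC_1$ at $0$. By
Remark \ref{cutoff}, applied to $\psi-\psi(0)$, we can change time on $M_2$ so
that this matrix becomes the new $\cC_2$ on a ball $\Omega=B_{r_0}\Subset N_1$ of
uniform radius. Here $B_\sigma=B(0,\sigma)$, and all balls are Euclidean. We
compose $U$ with the unitary map induced by the change of time. With $r=|x|$, we
then have
\begin{equation}\label{gauge}
(G_2-G_1)(\p_r,\cdot)=0,\qquad(\beta_2-\beta_1)(\p_r)=0\qquad\text{in }\Omega .
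\end{equation}

Put $F=\cC_2-\cC_1$. Let $\sigma_0>0$ be the largest radius such that $F=0$ in
$B_{\sigma_0}$. We assume that $\sigma_0<r_0$ and derive a contradiction. By
\eqref{match} and Corollary \ref{paths}, for $u\in\cH_1^\infty$ and
$w\in\cH_2^\infty$,
\begin{equation}\label{known}
Uu=u,\quad U^*w=w\quad\text{in }B_{\sigma_0},\qquad\quad U^*Uu=u\quad\text{in }\Omega .
\end{equation}
For $\sigma>\sigma_0$ put
\[
h=h(\sigma)=\sup_{B_\sigma}|F|>0 .
\]
Then $h\to0$ as $\sigma\downarrow\sigma_0$. Below, $\sigma$ is always close enough
to $\sigma_0$, and constants do not depend on $\sigma$. Since $F$ is a fixed
smooth function, interpolation gives $\|F\|_{C^m(B_\sigma)}\le C_mh^{7/8}$ for
every $m$.

\begin{lemma}\label{support}
There is a constant $C_0$ with the following property. If $R\ge\sigma_0/4$,
$B(z,R+C_0h)\subset B_\sigma$ and $v\in C_0^\infty(B(z,R))$, then $U\cA_1v$ is
supported in $\overline B(z,R+C_0h)$.
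\end{lemma}

\begin{proof}
Put $B=B(z,R)$ and $B^+=B(z,R+C_0h)$. Near $\p B$, solve
$|d\tau_\pm\pm\beta_1|_{g_1}=1$ with $\tau_\pm=0$ on $\p B$ and $\tau_\pm>0$
inside. The solutions are smooth and $d(\tau_++\tau_-)\ne0$ in a two-sided collar
of uniform width. Replace them by $\min(\tau_\pm,c_0)$, with a small fixed
$c_0>0$, and continue them by $c_0$ further inside. The set
$B\setminus B_{\sigma_0}$ lies within distance $\sigma-\sigma_0$ of $\p B$, so the
truncation does not affect a neighbourhood of it. Let ${\mathcal O}$ be the set of
Lemma \ref{doublecone} with $K=\overline B$.

We have $\cC_1\pm A(d\tau_\pm)\ge0$. Put
$\vartheta_\pm=(1-C_1h)\tau_\pm+C_1hc_0\ge\tau_\pm$. For large $C_1$,
\[
\cC_2\pm A(d\vartheta_\pm)\ge F+C_1h\,\cC_1\ge0\quad\text{in }B^+ .
\]
For large $C_0$, we also have $\vartheta_\pm<0$ on $\p B^+$. By the energy
inequality, a solution for $\cC_2$ that vanishes in $B^+$ at $t=0$ vanishes in
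${\mathcal O}$.

Let $w\in C_0^\infty(M_2^\inn\setminus\overline{B^+})$. Then $e^{t\cA_2}\cA_2w$
vanishes in ${\mathcal O}$. By \eqref{known}, the wave $U^*\cA_2w$ vanishes in the
part of ${\mathcal O}$ over $B_{\sigma_0}$. By Lemma \ref{doublecone}, it vanishes
in all of ${\mathcal O}$. Hence $(w,U\cA_1v)=-(U^*\cA_2w,v)=0$.
\end{proof}

The next lemma takes the place of unique continuation for the second medium.

\begin{lemma}\label{control}
Let $m\ge2$, and let $B=B(z,R)\subset B_\sigma$ with $R\ge\sigma_0/2$. If
$u\in\cH_1^\infty$ vanishes in $B$, then
\[
\sup_{B}|\cA_2Uu|\le C_m\,h^{m/8}\,\|u\|_{H^{m+6}(M_1)} .
\]
\end{lemma}

\begin{proof}
Put $B^-=B(z,R-2C_0h)$ and
\[
V_1=\cA_1C_0^\infty(B^-),\qquad V_2=\cA_2C_0^\infty(B).
\]
Give $V_j$ the norm $|w|_j=\|\cA_j^mw\|$, which by \eqref{elliptic} is equivalent
to the $H^m$-norm. For $w\in V_1$, the $2$-form $\cC_2Uw$ is smooth and closed,
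and it has compact support in $B$ by Lemma \ref{support}. So it has a primitive
with compact support in $B$. Thus $UV_1\subset V_2$. By \eqref{known}, $U$
preserves on $V_1$ both the $L^2$-norm and the norm $|\cdot|_1$.

\emph{The two spaces have almost the same spectrum.} Let
$\kappa_{j,1}\ge\kappa_{j,2}\ge\dots$ be the eigenvalues of the form $\|w\|^2$
with respect to $|w|_j^2$, on the completion $\overline V_j$. Comparison with the
embedding $H^m_0(B)\subset L^2(B)$ gives $\kappa_{j,n}\le Cn^{-2m/3}$. Let
$\Theta:B^-\to B$ be the dilation about $z$. The map
$w\mapsto\cC_1^{-1}\Theta^*(\cC_2w)$ is a bijection from $V_2$ onto $V_1$. Since
\[
\|\Theta_*\cC_1-\cC_2\|_{C^m(B)}\le Ch^{7/8},
\]
it changes each of the two norms by a factor $1+O(h^{7/8})$. By the min-max
principle, $\kappa_{2,n}\le(1+Ch^{7/8})\kappa_{1,n}$ for all $n$. With
$\lambda=h^{-1/4}$ we obtain
\begin{equation}\label{dets}
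\sum_n\log\frac{1+\lambda^{2m}\kappa_{2,n}}{1+\lambda^{2m}\kappa_{1,n}}
\le Ch^{7/8}\sum_n\min\big(1,\lambda^{2m}n^{-2m/3}\big)
\le Ch^{7/8}\lambda^3\le\log2 .
\end{equation}

\emph{Hence $UV_1$ almost fills $V_2$.} Let $V'$ be the closure of $UV_1$ in
$\overline V_2$, and let $V''$ be its orthogonal complement there. The form
$b(w)=|w|_2^2+\lambda^{2m}\|w\|^2$ is represented on $\overline V_2$ by the
identity plus a non-negative trace class operator. Its Schur complement on $V''$
is the operator $\Sigma$ with
\[
\langle\Sigma w'',w''\rangle=\min_{w'\in V'}b(w''-w')\ge|w''|_2^2 .
\]
The determinant of $b$ on $\overline V_2$ is the product of its determinant on
$V'$ and $\det\Sigma$. Since $U$ preserves both norms, \eqref{dets} says that
$\det\Sigma\le2$. All eigenvalues of $\Sigma$ are at least $1$, so $\Sigma\le2$.
Consequently, for every $w\in V_2$ there is $w'\in V'$ with
\[
\|w-w'\|\le\sqrt2\,h^{m/4}\,|w|_2 .
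\]

Now let $u$ vanish in $B$. By \eqref{known}, $Uu$ is $L^2$-orthogonal to $V'$.
Taking $w=\cA_2v$ we get
\[
|(\cA_2Uu,v)|\le Ch^{m/4}\|u\|\,\|v\|_{H^{m+1}},\qquad v\in C_0^\infty(B).
\]
So $\|\cA_2Uu\|_{H^{-m-1}(B)}\le Ch^{m/4}\|u\|$. On the other hand,
$\|\cA_2Uu\|_{H^{m+5}}\le C\|u\|_{H^{m+6}}$ by \eqref{elliptic}. Interpolation
between these two bounds gives the claim for the norm of $H^2(B)$, which embeds in
$C(\overline B)$.
\end{proof}

\subsection{Reduction to a differential operator}

For $v\in C_0^\infty(\Omega)$ put
\[
\cK v=U\cA_1^2v=\cA_2U\cA_1v .
\]
By \eqref{elliptic}, $\|\cK v\|_{H^k}\le C_k\|v\|_{H^{k+2}}$. By \eqref{known},
$\cK v=\cA_1^2v$ in $B_{\sigma_0}$.

\begin{lemma}\label{jet}
Let $L=84$ and $x\in B_\sigma$. If all derivatives of $v\in C_0^\infty(\Omega)$ of
order less than $L$ vanish at $x$, then $|\cK v(x)|\le Ch^2\|v\|_{C^L}$.
\end{lemma}

\begin{proof}
We may assume that $|x|>\sigma_0$. Put $\delta=h^{1/40}$. Let $v_0$ be the product
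of $v$ and a standard cutoff that equals $1$ in $B(x,\delta)$ and is supported in
$B(x,2\delta)$. Then
\[
|\cK v_0(x)|\le C\|v_0\|_{H^4}\le C\delta^{L-4}\|v\|_{C^L}=Ch^2\|v\|_{C^L}.
\]
The ball $B'=B(x/2,|x|/2)$ touches $B_{|x|}$ from the inside at $x$, and
$|x|^2-|y|^2\ge|x-y|^2$ for $y\in B'$. With a cutoff in the variable
$(|x|^2-|y|^2)/\delta^2$ we can therefore write $v-v_0=v'+v''$, where
\[
v'=0\text{ in }B',\qquad \supp v''\subset B_{|x|-c\delta^2},\qquad
\|v'\|_{C^k}\le C\delta^{-2k}\|v\|_{C^k}.
\]
Since $h=o(\delta^2)$, Lemma \ref{support} gives $\cK v''(x)=0$. Lemma
\ref{control}, with $m=32$, $B=B'$ and $u=\cA_1v'$, gives
$|\cK v'(x)|\le Ch^4\delta^{-78}\|v\|_{C^{39}}\le Ch^2\|v\|_{C^L}$.
\end{proof}

For a fixed smooth function $a$, define its \emph{order} by
\[
\nu(a)=\sup\Big\{\gamma\ge0:\ \sup_{B_\sigma}|a|=O(h^\gamma)\text{ as }
\sigma\downarrow\sigma_0\Big\}.
\]
The order of a tensor or a differential operator is the least order of its
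coefficients. We have
\[
\nu(F)=1,\qquad\nu(a+b)\ge\min(\nu(a),\nu(b)),\qquad\nu(ab)\ge\nu(a)+\nu(b),
\qquad\nu(\p_ia)\ge\nu(a).
\]
The last inequality follows by interpolation with a high $C^m$-norm of $a$.

Fix $\zeta\in C_0^\infty(\Omega)$ equal to $1$ near $\overline B_{\sigma_0}$.
Define the differential operator $P=\sum_{|\alpha|<L}P_\alpha(x)\p^\alpha$ by
\[
P_\alpha(x)e=\cK\big(\zeta\,(\cdot-x)^\alpha e/\alpha!\big)(x),\qquad e\in\R^6 .
\]
Its coefficients are smooth and do not depend on $\sigma$, and $P=\cA_1^2$ in
$B_{\sigma_0}$. By Taylor's formula and Lemma \ref{jet}, $\nu(\cK v-Pv)\ge2$ for
every $v$. Moreover $\cA_2\cK=\cK\cA_1$, and $\cK d=0$ on $\R^2$-valued functions.
Applying these identities to monomials multiplied by $\zeta$, we obtain
\begin{equation}\label{Peq}
\nu(\cA_2P-P\cA_1)\ge2,\qquad\nu(Pd)\ge2 .
\end{equation}

\subsection{Local uniqueness}

For a differential operator $Q$ of degree less than $L$ and a symmetric matrix
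function $F$, put
\[
{\mathcal L}(Q,F)=\big([\cA_1,Q]-\cC_1^{-1}F\cA_1^3,\ Qd\big).
\]
For $X=(Y,\psi)$ let $Q_X=(L_Y+\psi\cA_1)\cA_1^2$, and let $F_X$ be the gauge
change of $\cC_1$. By \eqref{commutator}, ${\mathcal L}(Q_X,F_X)=0$. The next
lemma says that these are the only solutions that vanish in $B_{\sigma_0}$, and
that this holds stably.

\begin{lemma}\label{linear}
If $Q$ and $F$ vanish in $B_{\sigma_0}$, there is a smooth $X$, vanishing in
$B_{\sigma_0}$, such that $\nu(Q-Q_X,F-F_X)\ge\nu({\mathcal L}(Q,F))$.
\end{lemma}

\begin{proof}
Put ${\sf A}(\xi)=\cC_1^{-1}A(\xi)$. For generic $\xi$ this matrix is
diagonalizable. Its kernel is $\C^2\otimes\xi$, and its nonzero eigenvalues are
the two roots $\omega$ of \eqref{cone}. The third degree part of $Q_X$ has the
symbol $(Y\cdot\xi+\psi{\sf A}(\xi)){\sf A}(\xi)^2$, which depends pointwise and
injectively on $X$. Choose a smooth pointwise linear map $\Lambda$, acting on the
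coefficients of degree three, with $\Lambda(Q_X)=X$. After subtracting $(Q_X,F_X)$
with $X=\Lambda(Q)$, we may assume that $\Lambda(Q)=0$.

We apply Lemma A of the Appendix to the system $({\mathcal L},\Lambda)$. Its
unknowns are the coefficients $Q_\alpha$, with weight $2-|\alpha|$, and the
entries of $F$, with weight $0$. In $[\cA_1,Q]-\cC_1^{-1}F\cA_1^3$, the
coefficient of $\p^\alpha$ is an equation of weight $3-|\alpha|$. Terms in which a
derivative falls on $\cC_1$ have lower weight. So a vector in the kernel of the
symbol at $(x,\eta)$ consists of a matrix polynomial $q(\xi)$ and a symmetric
matrix $F$ such that
\begin{equation}\label{symbol}
{\sf A}(\xi+\eta)q(\xi)-q(\xi){\sf A}(\xi)=\cC_1^{-1}F{\sf A}(\xi)^3,\qquad
q(\xi)(\C^2\otimes\xi)=0,\qquad\Lambda(q)=0,
\end{equation}
with $\cC_1$ frozen at $x$. Let $\eta\in\C^3\setminus\{0\}$. Apply the first
equation to $e$ and multiply by $\cC_1e'$, with $e,e'$ as in \eqref{ortho}. This
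gives $\omega^3\,e'\cdot Fe=0$. So $F=F_{X,\eta}$ by Lemma \ref{algebra}.

Let $q_X$ be the polynomial defined by
$Q_{e^{\eta\cdot x}X}=e^{\eta\cdot x}q_X(\p)$ for the frozen medium. Then
$q'=q-q_X$ satisfies ${\sf A}(\xi+\eta)q'=q'{\sf A}(\xi)$ and vanishes on
$\C^2\otimes\xi$. The cone \eqref{cone} is irreducible and is not invariant under
any translation. Hence, for generic $\xi$, no nonzero eigenvalue of ${\sf A}(\xi)$
is an eigenvalue of ${\sf A}(\xi+\eta)$. Therefore $q'=0$. Finally
$X=\Lambda(q_X)=\Lambda(q)=0$. The symbol is thus injective, and Lemma A gives the
claim.
\end{proof}

\begin{proof}[End of the proof of Proposition \ref{local}]
Put $Q=P-\cA_1^2$ and $\gamma=\min(1,\nu(Q))\ge0$. We have
$\cA_2=\cA_1-\cC_1^{-1}F\cA_1$ up to terms quadratic in $F$. Hence \eqref{Peq}
gives $\nu({\mathcal L}(Q,F))\ge1+\gamma$. By Lemma \ref{linear},
\[
\nu(Q-Q_X,F-F_X)\ge1+\gamma
\]
for some $X=(Y,\psi)$ that vanishes in $B_{\sigma_0}$. The metric $G$ and the form
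$\beta$ are smooth natural functions of the medium. So \eqref{gauge} shows that
\[
(L_YG_1)(\p_r,\cdot)\qquad\text{and}\qquad(L_Y\beta_1+d\psi)(\p_r)
\]
have order at least $1+\gamma$. In polar coordinates
$G_1=dr^2+G_{ab}\,dy^ady^b$, and the components of the first tensor are
$2\p_rY^r$ and $\p_aY^r+G_{ab}\p_rY^b$. Integrating from $r=\sigma_0$, we find in
turn that $Y^r$, $Y^b$ and $\psi$ have order at least $1+\gamma$. Hence
$\nu(F)\ge1+\gamma$ and $\nu(Q)\ge1+\gamma$. The second inequality forces
$\gamma=1$, and then the first contradicts $\nu(F)=1$. Thus $F=0$ in $\Omega$.
\end{proof}

\subsection{Reconstruction of the manifold}\label{s:global}

It remains to patch the local equivalences together. For a smooth source $k$ with
compact support in $M^\inn\times\R$, the retarded and advanced solutions are
\[
u^k(t)=\int_{-\infty}^te^{(t-s)\cA}k(s)\,ds,\qquad
w^k(t)=\int_t^\infty e^{(t-s)\cA}k(s)\,ds .
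\]
They satisfy $\int(u^k,l)\,dt=\int(k,w^l)\,dt$.

\begin{lemma}\label{separate}
Let a medium be non-birefringent on a connected open set $N\subset M^\inn$, and
let $O_1\Subset N$ be a ball. Let $\Xi$ be a gauge map between open subsets of
$N\setminus\overline O_1$. If $\Xi^*u^k=u^k$ for all $k$ supported in
$O_1\times\R$, then $\Xi$ is the identity.
\end{lemma}

\begin{proof}
Suppose first that $\Xi$ moves some point of $N$. Then there are disjoint small
closed balls $b,b'$ about this point and its image with the following property.
For every source $l$ supported close to the centre of $b$, there is a source $l'$
in $b'$ such that $\int(u^k,l-l')\,dt=0$ for all $k$. If $\Xi$ is only a
non-trivial shift of time, then on some ball $b$ each $u^k$ is periodic in $t$ and
vanishes in the past. So it is zero, and the same property holds with $l'=0$.

In both cases $w=w^{l-l'}$ vanishes in $O_1\times\R$. By Corollary \ref{paths}, it
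vanishes in $(N\setminus(b\cup b'))\times\R$. Hence its restriction to $b$,
extended by zero, is $w^l$. For large negative $t$, the field $\p_tw$ is a wave in
$N$, so it vanishes in $b$ too. This means that
$\int e^{-s\cA}l(s)\,ds\in\ker\cA$. That is false for $l=\zeta(s)v$ if
$\cA v\ne0$ and $\zeta$ is close to the Dirac measure.
\end{proof}

\begin{proof}[Proof of Theorems \ref{main} and \ref{region}]
Consider the germs of equivalences from $(N_1,\cC_1)$ into $(M_2^\inn,\cC_2)$,
with the usual sheaf topology. Let $\cG$ be the connected component that contains
the identity germs over $O'$. The source and target projections
$\pi_j:\cG\to N_j$ are local diffeomorphisms. By \eqref{UinO} and Corollary
\ref{paths}, every germ in $\cG$ satisfies \eqref{match}.

\emph{The projections are injective.} Join two given germs $\Psi,\Psi'\in\cG$ to
an identity germ over $O'$ by piecewise smooth paths. Choose a ball
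$O_1\Subset O'$ whose closure misses both projections of these paths. For $k$
supported in $O_1\times\R$ we have $u_1^k=u_2^k$ in $O$, by Lemma \ref{Ulemma}.
Corollary \ref{paths} propagates this along the paths, so
\[
u_1^k=\Psi^*u_2^k,\qquad u_1^k=\Psi'^*u_2^k
\]
near the respective base points. If $\pi_1\Psi=\pi_1\Psi'$, apply Lemma
\ref{separate} to $\Psi'\Psi^{-1}$ in $N_2$. If $\pi_2\Psi=\pi_2\Psi'$, apply it
to $\Psi^{-1}\Psi'$ in $N_1$. In both cases $\Psi=\Psi'$. Thus $\cG$ is a single
equivalence $\Psi=(\Phi,\psi)$ from $\pi_1\cG$ onto $\pi_2\cG$.

\emph{Boundary points correspond.} Let $x_n\in\pi_1\cG$, and suppose that
$x_n\to x\in M_1$ and $\Phi(x_n)\to y\in M_2$. We claim that $x$ is an interior
point if and only if $y$ is. Since $\Phi$ is an isometry, we may assume that
$D\Phi(x_n)$ converges. Suppose that $x\in M_1^\inn$ and $y\in\p M_2$. For
$u\in\cH_1^\infty$, the wave $Uu$ is Lipschitz in the space variable, uniformly in
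$t$, and its electric field is normal at $y$. By \eqref{match}, the electric field
of $u$ at $x$ then lies on a line that does not depend on $u$. This is absurd,
because $u=\cA_1v$ with $v\in C_0^\infty$ takes arbitrary values at $x$. The other
case follows in the same way from the second identity in \eqref{match}.

\emph{The projections are onto.} If $x\in N_1$ is a limit of points
$x_n\in\pi_1\cG$, then the points $\Phi(x_n)$ stay in a compact subset of
$M_2^\inn$. Proposition \ref{local}, applied at $x_n$ for large $n$, shows that
$x\in\pi_1\cG$. So $\pi_1\cG=N_1$. The conclusions of Lemma \ref{Ulemma} are
symmetric in the two media, so also $\pi_2\cG=N_2$. The equivalence is the
identity on $O'$. In the situation of Theorem \ref{region} we have $O'=O$, and
removing the cap proves that theorem.

In Theorem \ref{main}, $N_1=M_1^\inn$. By the correspondence of boundary points,
$\Phi(N_1)$ is closed in $M_2^\inn$, and hence equal to it. The isometry $\Phi$ of
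the interiors extends smoothly to the boundary, as one sees in boundary normal
coordinates. So does $\psi$, because $d\psi=\beta_1-\Phi^*\beta_2$. On the other
components of $O$ we have $u_2^k=u_1^k=\Psi^*u_2^k$, so $\Psi$ is the identity
there by Lemma \ref{separate}. Removing the cap and undoing the change of time of
Section \ref{s:U}, we get an equivalence of the original media that is the
identity on $\Gamma_0$. An isometry is determined by its values on an open part of
the boundary, and $\psi$ is determined by $d\psi$ and one value. Hence the
equivalence does not change as $\Gamma_0$ increases to $\Gamma$, and it is the
identity on all of $\Gamma$.
\end{proof}

\subsection{Inverse problem in $\R^3$}

\begin{corollary}\label{euclid}
Let $M_1,M_2\subset\R^3$ be bounded smooth domains that lie on the same side of a
common open boundary part $\Gamma$. Let $\epsilon_j,\mu_j$ be smooth symmetric
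positive definite matrices on $\overline M_j$. Assume that
$\mu_1=\alpha^2\epsilon_1$ with a function $\alpha$, and that
$\cZ^T_{\Gamma,1}=\cZ^T_{\Gamma,2}$ for some $T>2\rad_\Gamma(M_1)$. Then there is
a diffeomorphism $\Phi:\overline M_1\to\overline M_2$ with
$\Phi|_\Gamma={\rm id}$ and
\[
\epsilon_2\circ\Phi=\frac{D\Phi\,\epsilon_1\,D\Phi^T}{\det D\Phi},\qquad
\mu_2\circ\Phi=\frac{D\Phi\,\mu_1\,D\Phi^T}{\det D\Phi}.
\]
In particular, the second medium also has scalar impedance.
\end{corollary}

\begin{proof}
Here $\beta_1=\beta_2=0$, so $d\psi=0$ in Theorem \ref{main}.
\end{proof}

\begin{remark}
For $\beta_1=0$ the bound on $T$ cannot be lowered. If $T<2\rad_\Gamma(M_1)$, no
signal from $\Gamma$ reaches a small neighbourhood of a farthest point and returns
within time $T$. The medium can be made birefringent there without changing
$\cZ^T_\Gamma$. For $\beta_1\ne0$ we do not claim that the bound is optimal.
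\end{remark}

\subsection{Outlook}\label{outlook}

One expects the data for all times to determine an anisotropic medium also inside
its birefringent region. We have not proved this. The essential use of the single
light cone is in Lemma \ref{support}, where unique continuation and finite speed
of propagation fill the same domain up to an error $O(h)$. With two speeds the gap
between these domains is governed by the birefringence, and it need not be small
in terms of $h$. Lemma \ref{control} uses only that inclusion of supports, so any
other proof of the inclusion would carry it over to birefringent media.

\section*{Appendix: Systems of finite type}

We prove the form of a classical fact, see \cite{Sp}, that was used in Lemma
\ref{linear}. Let ${\mathcal L}a=b$ be a linear system with smooth coefficients
near a closed ball $\overline B_{\sigma_1}$, where $\sigma_1>\sigma_0$. Give each
unknown $a_i$ an integer weight $w_i$, and give $\p^\alpha a_i$ the weight
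$w_i+|\alpha|$. Give each equation a weight not smaller than that of any of its
terms. The \emph{symbol} is obtained by keeping the terms of exactly that weight
and replacing $\p$ by $\eta$.

\begin{lemmaA}
Suppose that the symbol is injective for all $x\in\overline B_{\sigma_1}$ and all
$\eta\in\C^3\setminus\{0\}$. There are $C$ and $k$ such that every smooth solution
$a$ that vanishes in $B_{\sigma_0}$ satisfies
\[
\sup_{B_\sigma}|a|\le C\|b\|_{C^k(B_\sigma)},\qquad\sigma_0<\sigma\le\sigma_1 .
\]
\end{lemmaA}

\begin{proof}
Fix $x$. The rows of the symbol generate a graded submodule of the free
$\C[\eta]$-module whose generators have degrees $w_i$. The quotient is supported
at $\eta=0$. By the Nullstellensatz, it vanishes in some degree $N>\max w_i$.
Vanishing in degree $N$ is an open condition on $x$, and it implies vanishing in
all higher degrees. So one $N$ serves for all $x$.

Differentiate the equations and use a partition of unity. Every derivative of $a$
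of weight $N$ is then a combination, with smooth coefficients, of derivatives of
$b$ and of derivatives of $a$ of lower weight. Hence the vector ${\bf a}$ of all
derivatives of weight less than $N$ satisfies
$|\p_r{\bf a}|\le C|{\bf a}|+C\|b\|_{C^k(B_\sigma)}$ in $B_\sigma$. It vanishes at
$r=\sigma_0$, and Gronwall's inequality completes the proof.
\end{proof}

\end{document}
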